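\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OK}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Discrepancy for Half-Spaces and Rotated Boxes: Explicit Point Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how evenly $N$ explicitly given points can be spread in the unit cube of $\R^d$, when evenness is tested against half-spaces, rotated boxes, or other convex polyhedra with a bounded number of facets. The least possible \emph{discrepancy} has exponent $\frac12-\frac1{2d}$, but the sets known to attain it come from random choices or from the pigeonhole principle. For every $d\ge2$ and $\varepsilon>0$, we give a closed formula for $N$ points with discrepancy $O(N^{1/2-1/(2d)+\varepsilon})$. Each point of a cubic grid is moved inside its cell by an amount computed from linear forms with coefficients in a \emph{cyclic number field}. The proof iterates, around the Galois group, the counting argument behind the Boshernitzan--Dyson theorem on spacings. We conclude with an explicit construction having the optimal exponent $1/4$, again up to $\varepsilon$, in Roth's disc segment problem.
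\end{abstract}

\maketitle

\section{Introduction}

\subsection{Numerical Motivation}

A quasi-Monte Carlo rule estimates the volume of a region by the proportion of $N$ sample points that it contains. For boxes with sides parallel to the axes, classical formulas give points for which the error is $(\log N)^{O(1)}/N$. Often, however, the boundary of the region is flat but its direction is not known in advance. This happens when the edge of a polygon crosses a pixel in computer graphics \cite{DEM}. The classical guarantees then no longer apply. Lattices do particularly badly, since a lattice with $N$ points per unit volume leaves an empty slab of width $\gg N^{-1/d}$ between two of its hyperplanes.

The usual remedy is \emph{jittered sampling}: divide the cube into $N$ equal cells and choose a random point in each. A hyperplane meets $O(N^{1-1/d})$ cells, and the errors made in those cells cancel down to about the square root of their number. Our aim is to obtain the same cancellation, for all hyperplanes at once, from a formula.

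\subsection{Mathematical Problem}

Fix $d\ge2$ and $k\ge1$. By a \emph{$k$-polyhedron} we mean an intersection of at most $k$ half-spaces, each open or closed. For a collection $P$ of $N$ points of $[0,1)^d$, counted with multiplicity, let
\[
D_k(P)=\sup_C\Big|\#(P\cap C)-N\vol\big(C\cap[0,1)^d\big)\Big|,
\]
where $C$ ranges over the $k$-polyhedra in $\R^d$. Thus $D_1$ is the discrepancy for half-spaces, $D_{d+1}$ bounds the discrepancy for simplices, and $D_{2d}$ bounds the discrepancy for boxes in arbitrary position.

We are interested in \emph{explicit} collections $P$ for which $D_k(P)$ has the least possible exponent. By this we mean that the points are given by a formula, with no random choice and no search among configurations.

We write $e(t)=e^{2\pi it}$, and $|\cdot|$ is the Euclidean norm of a vector or the cardinality of a finite set. Constants implied by $O$ and $\ll$ may depend on $d$, $k$, $\varepsilon$ and the prime $p$ introduced below. They never depend on the number of points or on the test set.

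\subsection{Previous Works}

Schmidt \cite{SCHMIDT} discovered that allowing boxes to rotate forces the discrepancy to grow like a power of $N$, and Beck \cite{BECK2} found the correct exponent $\frac12-\frac1{2d}$. Roth asked the analogous question for points in a disc tested against half-planes. Beck \cite{BECK1} showed that the exponent in this \emph{disc segment problem} is $1/4$. Alexander \cite{ALEX1,ALEX2} then proved the lower bound $\gg N^{1/4}$ for disc segments, as well as
\begin{equation}\label{EQ:LOWER}
D_1(P)\gg N^{\frac12-\frac1{2d}}\qquad\text{for every $P$ with $N$ points.}
\end{equation}

In the other direction, Beck's method of jittered sampling shows that there exist sets with $D_k(P)\ll N^{1/2-1/(2d)}\sqrt{\log N}$; see \cite{BC,MATBOOK}. Matou\v{s}ek \cite{MAT} removed the logarithm for half-spaces by partial coloring. Both are existence proofs. Jittered sampling can be turned into a deterministic search taking time polynomial in $N$, but this provides no formula for the points.

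Constructions without randomness are known for weaker requirements. If the directions of the facets are fixed in advance, then suitable lattices work; see Colzani, Gigante and Travaglini \cite{CGT}. If the supremum is replaced by a mean square, then regular point sets can be optimal. For this, see Chen and Travaglini \cite{CT} and, on the sphere, Beltr\'an, Marzo and Ortega-Cerd\`a \cite{BMO}.

For the supremum over all directions, the best explicit bound that we know from the literature is $N^{1/2}(\log N)^{O(1)}$. It follows from Weil's estimate for Korobov's points $(t,t^2,\dots,t^d)/N$ modulo $1$, with $N$ prime (see \cite{HW}), together with the lemmas in our appendix. Independent random points already do this well. The corresponding problem for spherical caps is recorded as open in \cite{ABD,BG}.

Our starting point is the work of Bleher, Homma, Ji, Roeder and Shen \cite{BHJRS} on the spacings between the fractional parts $\{m\cdot\omega\}$, where $m$ ranges over the integer points of a dilated convex region. They present the theorem of Boshernitzan and Dyson that the number of distinct spacings is bounded when $1,\omega_1,\dots,\omega_d$ form a basis of a number field, and they show that the spacings then fall into finitely many classes modulo units. The mechanism is as follows. The spacings are algebraic integers of controlled size. The difference of two of them is again such an integer, so its norm is at least $1$. Hence there is room for only boundedly many. Lemma~\ref{LEM:BOX} is the form of this argument that we use.

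We combine it with Beck's jittering and with Weyl differencing. The way in which we pass from one Galois conjugate to the next was suggested by two constructions over finite fields: Gabidulin's rank-metric codes \cite{GAB} and the folded subspace designs of Guruswami and Kopparty \cite{GK}.

\subsection{Main Results}

Fix an odd prime $p$ such that $n=(p-1)/2>d$, and a primitive root $\gamma$ modulo $p$. Put
\[
\theta_i=2\cos(2\pi\gamma^i/p),\qquad G(X)=\prod_{i=d}^{n-1}(X-\theta_i).
\]
The number $\theta_i$ depends only on $i$ modulo $n$. For $j\in\R^d$, division with remainder gives a unique polynomial of the form
\[
T_j(X)=\sum_{a=0}^{n-d-1}\ell_a(j)X^a+\sum_{b=1}^{d}j_bX^{n-d-1+b}
\]
that is divisible by $G$. The $\ell_a$ are linear forms whose coefficients are algebraic integers.

\begin{defn}\label{DEF:POINTS}
Let $R\ge1$ be an integer, and let $q$ be the least prime with $q\equiv1\pmod p$ and $q\ge R^{d-1}$. Fix $\xi\in\F_q^\times$ of order $p$, and put $\rho_i=\xi^{\gamma^i}+\xi^{-\gamma^i}$. For $j\in\Z^d$, let $H_j\in\Z[X]$ be obtained from $T_j$ by replacing each $\ell_a(j)$ with $\lfloor\ell_a(j)\rfloor$. Define $y(j)\in\{0,\dots,q-1\}^d$ by
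\[
y_s(j)\equiv H_j(\rho_0)\,H_j(\rho_s)\pmod q,\qquad s=1,\dots,d.
\]
With $J=\{0,\dots,R-1\}^d$, the \emph{algebraically jittered grid} is
\[
P_R=\Big\{\frac1R\Big(j+\frac{y(j)}{q}\Big)\ :\ j\in J\Big\}\subset[0,1)^d.
\]
\end{defn}

Once $q$ and $\xi$ are given, each point is found by taking $n-d$ integer parts and performing a bounded number of operations modulo $q$. The prime number theorem for progressions gives
\begin{equation}\label{EQ:Q}
R^{d-1}\le q\ll R^{d-1}.
\end{equation}

\begin{thm}\label{THM:CUBE}
For all $R$ and $k$, the set $P_R$ of $N=R^d$ points satisfies
\[
D_k(P_R)\ll N^{\frac12-\frac1{2d}+\frac{2d}{n}}.
\]
\end{thm}

\begin{cor}\label{COR:ALLN}
For every $\varepsilon>0$ and every $N$, there is an explicit collection $P$ of $N$ points in $[0,1)^d$ such that $D_k(P)\ll N^{1/2-1/(2d)+\varepsilon}$ for every $k$.
\end{cor}

By (\ref{EQ:LOWER}), the exponent $\frac12-\frac1{2d}$ cannot be lowered. Thus Corollary~\ref{COR:ALLN} solves the explicit construction problem for half-spaces, simplices and rotated boxes in every dimension, up to the factor $N^\varepsilon$. The same holds for Roth's problem.

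\begin{thm}\label{THM:DISC}
Let $\Omega$ be a closed disc of area $N$, and let $\varepsilon>0$. There is an explicit collection $P$ of $N$ points in $\Omega$ such that, for every half-plane $C$,
\[
\big|\#(P\cap C)-\area(\Omega\cap C)\big|\ll N^{\frac14+\varepsilon}.
\]
\end{thm}

Both theorems rest on an estimate for exponential sums. A \emph{slab} will be a set of the form $\{z\in\R^d:|\nu\cdot z-b|\le\sqrt d\}$ with $|\nu|=1$. A slab contains $O(R^{d-1})$ points of $J$. Throughout the paper we write
\[
Z=R^{\frac{d-1}2+\frac{3d^2}{2n}},\qquad L=\log(3R).
\]

\begin{thm}\label{THM:SLAB}
Uniformly over all slabs $\Sigma$, all $\lambda\in\R^d$ and all nonzero $m\in\F_q^d$,
\[
\Big|\sum_{j\in J\cap\Sigma}e\Big(\lambda\cdot j+\frac{m\cdot y(j)}{q}\Big)\Big|\ll ZL^{2n+2}.
\]
\end{thm}

That is, when $n$ is large there is nearly square-root cancellation along every hyperplane, however well or badly its direction is approximated by rationals.

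Section~\ref{SEC:FIELD} sets up the number field. Section~\ref{SEC:PAIRS} contains the main step, a bound for the number of \emph{resonant pairs} that arise from Weyl differencing. We encode $n$ such pairs by $2n$ algebraic integers, and show that once $3d-1$ of these are known, each of the others has only boundedly many possible values. Theorem~\ref{THM:SLAB} is proved in Section~\ref{SEC:SLAB}, and the discrepancy bounds in Sections~\ref{SEC:CUBE} and~\ref{SEC:DISC}.

The argument uses the flatness of the boundaries, and we do not know the answer to the following.

\begin{quest}
Can the exponent $\frac12-\frac1{2d}$ be approached explicitly for balls, or for spherical caps? For polyhedra, can the factor $N^\varepsilon$ be replaced by a power of $\log N$?
\end{quest}

\section{The Algebraic Setting}\label{SEC:FIELD}

We recall some standard facts about real cyclotomic fields; see \cite{WASH}. The field $K=\Q(\theta_0)$ is totally real of degree $n$. Its ring of integers is $\OK=\Z[\theta_0]$, and its discriminant is $D=p^{n-1}$. Its Galois group is generated by the automorphism $\sigma$ with $\sigma\theta_i=\theta_{i+1}$. For $h\in K$, let
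\[
x(h)=(h,\sigma h,\dots,\sigma^{n-1}h)\in\R^n,
\]
with coordinates numbered from $0$ to $n-1$. Then $x(h)\cdot x(h')=\Tr(hh')$, and $x(\OK)$ is a lattice of covolume $\sqrt D$. The dual lattice is $x(\OK^\vee)$, where $\OK^\vee=\{\eta\in K:\Tr(\eta\OK)\subset\Z\}$. We have $D\OK^\vee\subset\OK$.

Sending $e(1/p)$ to $\xi$ defines a ring homomorphism $\Z[e(1/p)]\to\F_q$. Let $\varphi_0$ be its restriction to $\OK$, and put $\varphi_s=\varphi_0\circ\sigma^s$. Then
\begin{equation}\label{EQ:PHI}
\varphi_s(\theta_g)=\rho_{g+s},\qquad \Tr(h)\equiv\sum_{s=0}^{n-1}\varphi_s(h)\pmod q\quad(h\in\OK).
\end{equation}
Since $\rho_0,\dots,\rho_{n-1}$ are distinct, the map $(\varphi_0,\dots,\varphi_{n-1})$ is an isomorphism from $\OK/q\OK$ onto $\F_q^n$. Note also that $D$ is nonzero modulo $q$.

In this section and the next, a \emph{box} is a product of $n$ closed intervals.

\begin{lem}\label{LEM:BOX}
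Let $B\subset\R^n$ be a box, and prescribe the values $\varphi_s(h)$ for $r$ different indices $s$. At most $1+\vol(B)/q^r$ elements $h\in\OK$ have these values and satisfy $x(h)\in B$.
\end{lem}

\begin{proof}
Cut $B$ along its first coordinate into $\lfloor\vol(B)/q^r\rfloor+1$ equal boxes, each of volume less than $q^r$. Suppose that two such elements lie in the same piece. Their difference belongs to an ideal of index $q^r$, so its norm is divisible by $q^r$. On the other hand, the norm is the product of the conjugates, so its absolute value is at most the volume of the piece. The difference is therefore zero.
\end{proof}

For $j\in\Z^d$, put $h(j)=H_j(\theta_0)\in\OK$. For $m\in\F_q^d$, define $Q_m:\OK\to\F_q$ by
\[
Q_m(h)=\varphi_0(h)\sum_{s=1}^dm_s\varphi_s(h).
\]
Since $\varphi_s(h(j))=H_j(\rho_s)$, we have
\begin{equation}\label{EQ:YQ}
m\cdot y(j)\equiv Q_m(h(j))\pmod q.
\end{equation}

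\begin{lem}\label{LEM:LIFT}
There is an invertible $d\times d$ matrix $M$, independent of $R$, such that
\[
x(h(j))=(Mj,0)+O(1)\qquad\text{for all }j\in\Z^d.
\]
\end{lem}

\begin{proof}
The coefficients of $H_j-T_j$ are at most $1$ in absolute value, so $\sigma^ih(j)=H_j(\theta_i)=T_j(\theta_i)+O(1)$. For $d\le i<n$ we have $T_j(\theta_i)=0$. Define $Mj=(T_j(\theta_i))_{0\le i<d}$ for $j\in\R^d$. If $Mj=0$, then $T_j$ has $n$ distinct roots and degree less than $n$, so $j=0$.
\end{proof}

\section{The Number of Resonant Pairs}\label{SEC:PAIRS}

Let $\nu\in\R^d$ be any unit vector. Let $A_0$ be the symmetric $d\times d$ matrix that fixes $\nu$ and multiplies the vectors orthogonal to $\nu$ by $1/R$. Let $A$ act on $\R^n$ as $A_0$ on the first $d$ coordinates and as the identity on the others. Thus $\det A=R^{1-d}$.

Fix a nonzero $m\in\F_q^d$. Let $\Gamma$ be the additive group of pairs $(u,v)\in\OK^2$ satisfying
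\begin{equation}\label{EQ:GAMMA}
\varphi_0(v)=D\sum_{s=1}^dm_s\varphi_s(u),\qquad
\varphi_s(v)=Dm_s\varphi_0(u)\ \ (1\le s\le d),\qquad
\varphi_s(v)=0\ \ (d<s<n).
\end{equation}

\begin{defn}
For $c\ge1$, the set of \emph{resonant pairs} is
\[
W(c)=\big\{(u,v)\in\Gamma\ :\ |Ax(u)|\le c,\ \ |A^{-1}x(v)|\le cq\big\}.
\]
\end{defn}

\begin{prop}\label{PROP:PAIRS}
For fixed $c$, we have $|W(c)|\ll R^{3d^2/n}$, uniformly in $\nu$ and $m$.
\end{prop}

In this section the implied constants may also depend on $c$. Given any $n$ resonant pairs $(u_0,v_0),\dots,(u_{n-1},v_{n-1})$, not necessarily distinct, we define elements of $\OK$ by
\[
U_g=\sum_{l=0}^{n-1}\theta_g^{\,l}\,u_l,\qquad V_g=\sum_{l=0}^{n-1}\theta_g^{\,l}\,v_l\qquad(g\in\Z).
\]
These sequences have period $n$. The Vandermonde matrix $(\theta_g^{\,l})_{0\le g,l<n}$ is invertible, so the two sequences determine the $n$ pairs. The next two lemmas show that each term is constrained only by terms with nearby indices.

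\begin{lem}\label{LEM:RESIDUES}
For every $g$,
\[
\varphi_0(V_g)=D\sum_{s=1}^dm_s\varphi_s(U_{g-s}),\qquad
\varphi_s(V_g)=Dm_s\varphi_0(U_{g+s})\ \ (1\le s\le d),
\]
and $\varphi_s(V_g)=0$ for $d<s<n$.
\end{lem}

\begin{proof}
By (\ref{EQ:PHI}), we have
\[
\varphi_s(V_g)=\sum_l\rho_{g+s}^{\,l}\varphi_s(v_l),\qquad
\varphi_0(U_{g+s})=\sum_l\rho_{g+s}^{\,l}\varphi_0(u_l),\qquad
\varphi_s(U_{g-s})=\sum_l\rho_g^{\,l}\varphi_s(u_l).
\]
Substituting (\ref{EQ:GAMMA}) into the first of these gives all three assertions.
\end{proof}

\begin{lem}\label{LEM:SIZES}
For every $g$, the following hold.
\begin{enumerate}
\item[(i)] We have $\sigma^iU_g=O(R)$ for $0\le i<d$, and $\sigma^iU_g=O(1)$ for $d\le i<n$. Moreover, $|x(V_g)|\ll q$.
\item[(ii)] The point $x(U_g)$ lies in a box of volume $O(q)$ that is determined by $U_{g-1},\dots,U_{g-d+1}$.
\item[(iii)] The point $x(V_g)$ lies in a box of volume $O(q^{n-1})$ that is determined by $V_{g-1},\dots,V_{g-d+1}$.
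\end{enumerate}
\end{lem}

\begin{proof}
Consider the vectors
\[
\mathbf u_g=(\sigma^iU_{g-i})_{0\le i<n},\qquad \mathbf v_g=(\sigma^iV_{g-i})_{0\le i<n}.
\]
Since $\sigma^i\theta_{g-i}=\theta_g$, we have $\mathbf u_g=\sum_l\theta_g^{\,l}x(u_l)$ and $\mathbf v_g=\sum_l\theta_g^{\,l}x(v_l)$. Hence, for every $g$,
\begin{equation}\label{EQ:DIAG}
|A\mathbf u_g|\ll1,\qquad|A^{-1}\mathbf v_g|\ll q.
\end{equation}
Note that $\sigma^iU_g$ is the $i$th coordinate of $\mathbf u_{g+i}$, and similarly for $V_g$. Since $A_0^{-1}$ has operator norm $R$ and $A$ has operator norm $1$, part (i) follows.

For (ii), factor $A_0$ as an orthogonal matrix times an upper triangular matrix $(\tau_{ii'})_{0\le i,i'<d}$ with positive diagonal. Then $\prod_i\tau_{ii}=R^{1-d}$. Applying row $i$ of the triangular matrix to the first $d$ coordinates of $\mathbf u_{g+i}$, we get from (\ref{EQ:DIAG}) that
\[
\tau_{ii}\,\sigma^iU_g+\sum_{i<i'<d}\tau_{ii'}\,\sigma^{i'}U_{g+i-i'}=O(1)\qquad(0\le i<d).
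\]
The sum involves only $U_{g-1},\dots,U_{g-d+1}$. So these elements confine $\sigma^iU_g$ to an interval of length $O(1/\tau_{ii})$. The other conjugates of $U_g$ are $O(1)$ by (i). The resulting box has volume $O(R^{d-1})$, which is $O(q)$ by (\ref{EQ:Q}).

For (iii), factor $A_0^{-1}$ in the same way, with diagonal entries $\tau'_{ii}$ whose product is $R^{d-1}$. The same argument confines $\sigma^iV_g$ to an interval of length $O(q/\tau'_{ii})$ when $i<d$, and of length $O(q)$ otherwise. The volume is $O(q^nR^{1-d})$, which is $O(q^{n-1})$ by (\ref{EQ:Q}).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:PAIRS}]
The number of possible pairs of sequences $(U_g),(V_g)$ is exactly $|W(c)|^n$. We bound this number by revealing the terms one at a time. Let $r\in\{1,\dots,d\}$ be the largest index with $m_r\ne0$.

First reveal $U_g$ for $-2d<g<d$. By Lemma~\ref{LEM:SIZES}(i) and Lemma~\ref{LEM:BOX} with no prescribed residues, each of these $3d-1$ terms has $O(R^d)$ possible values.

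Next reveal $V_g$ for $-d<g<0$. By Lemma~\ref{LEM:RESIDUES}, all $n$ residues $\varphi_s(V_g)$ are determined by the terms already revealed. By Lemma~\ref{LEM:SIZES}(i), the point $x(V_g)$ lies in a fixed box of volume $O(q^n)$. So Lemma~\ref{LEM:BOX} leaves $O(1)$ possible values for each of these terms.

Now let $g=0,1,\dots,n-1$ in turn. Suppose that we know $U_{g'}$ for $-2d<g'<g+r$, and $V_{g'}$ for $-d<g'<g$. This is true for $g=0$. By Lemma~\ref{LEM:RESIDUES}, we then know $\varphi_s(V_g)$ for every $s\ne r$. Indeed, for $s=0$ it depends on $U_{g-1},\dots,U_{g-d}$, for $1\le s<r$ it depends on $U_{g+s}$, and for $r<s<n$ it is zero. Thus $n-1$ residues of $V_g$ are prescribed, and Lemma~\ref{LEM:SIZES}(iii) places $x(V_g)$ in a known box of volume $O(q^{n-1})$. By Lemma~\ref{LEM:BOX}, there are $O(1)$ possible values of $V_g$.

Once $V_g$ is revealed, its remaining residue gives
\[
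\varphi_0(U_{g+r})=(Dm_r)^{-1}\varphi_r(V_g).
\]
Lemma~\ref{LEM:SIZES}(ii) places $x(U_{g+r})$ in a known box of volume $O(q)$. By Lemma~\ref{LEM:BOX} again, there are $O(1)$ possible values of $U_{g+r}$. After revealing it, we may pass to $g+1$.

At the end, a full period of each sequence is known. A term that is met twice because of periodicity has only one possible value the second time, so the bound is unaffected. Therefore $|W(c)|^n\ll R^{d(3d-1)}$, and the proposition follows on taking $n$th roots.
\end{proof}

\section{Exponential Sums over a Slab}\label{SEC:SLAB}

We first treat a smoothed sum over $\OK$. Keep $A$ and $m\neq0$ as in Section~\ref{SEC:PAIRS}.

\begin{prop}\label{PROP:SMOOTH}
Fix a smooth, compactly supported function $\psi:\R^n\to[0,1]$. For $x^0,\lambda\in\R^n$, let
\[
S=\sum_{h\in\OK}\psi\big(A(x(h)-x^0)\big)\,e\Big(\lambda\cdot x(h)+\frac{Q_m(h)}q\Big).
\]
Then $|S|\ll Z$, uniformly in $\nu$, $m$, $x^0$ and $\lambda$. The implied constant may depend on $\psi$.
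\end{prop}

\begin{proof}
Suppose that $\psi$ is supported in the ball of radius $c_1$ about the origin. For $u\in\OK$, put
\[
\psi_u(w)=\psi(w+Ax(u))\,\psi(w),\qquad f_u(z)=\psi_u(A(z-x^0)).
\]
These functions vanish identically unless $|Ax(u)|\le2c_1$. The derivatives of $\psi_u$ are bounded uniformly in $u$. Since $A$ is symmetric with determinant $R^{1-d}$, it follows that
\begin{equation}\label{EQ:DECAY}
|\widehat{f_u}(w)|\ll R^{d-1}\big(1+|A^{-1}w|\big)^{-n-1}.
\end{equation}
We have $Q_m(h+u)-Q_m(h)=Q_m(u)+B(u,h)$, where
\[
B(u,h)=\Big(\sum_{s=1}^dm_s\varphi_s(u)\Big)\varphi_0(h)+\sum_{s=1}^dm_s\varphi_0(u)\,\varphi_s(h).
\]
Expanding $|S|^2$ therefore gives
\begin{equation}\label{EQ:WEYL}
|S|^2\le\sum_{u\in\OK}\Big|\sum_{h\in\OK}f_u(x(h))\,e\big(B(u,h)/q\big)\Big|.
\end{equation}

Fix $u$. The map $h\mapsto e(B(u,h)/q)$ is a character of $\OK$ of order dividing $q$. So it equals $e(\Tr(\eta h))$ for the elements $\eta$ of one coset of $\OK^\vee$ in $q^{-1}\OK^\vee$. By Poisson summation, the inner sum in (\ref{EQ:WEYL}) is $D^{-1/2}\sum_\eta\widehat{f_u}(-x(\eta))$, where $\eta$ runs over this coset.

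For such an $\eta$, put $v=qD\eta\in\OK$. Then $\Tr(vh)\equiv DB(u,h)\pmod q$ for all $h\in\OK$. By (\ref{EQ:PHI}), the left side is congruent to $\sum_s\varphi_s(v)\varphi_s(h)$. The residues $\varphi_s(h)$ can be chosen independently, so we may compare coefficients. This gives exactly (\ref{EQ:GAMMA}), that is, $(u,v)\in\Gamma$. By (\ref{EQ:DECAY}), we conclude that
\[
|S|^2\ll R^{d-1}\sum_{\substack{(u,v)\in\Gamma\\ |Ax(u)|\le2c_1}}\Big(1+\frac{|A^{-1}x(v)|}{qD}\Big)^{-n-1}.
\]

Divide $\R^n$ into unit cubes, and group the pairs in this sum according to the cube containing $A^{-1}x(v)/(qD)$. Two pairs in the same group differ by an element of $W(c)$, where $c=\max(4c_1,D\sqrt n)$. So each group has at most $|W(c)|$ members. The sum of the weights over all the cubes converges. Hence $|S|^2\ll R^{d-1}|W(c)|$, and Proposition~\ref{PROP:PAIRS} gives $|S|^2\ll Z^2$.
\end{proof}

To pass to sharp cutoffs, we use the following norm.

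\begin{defn}\label{DEF:NORM}
For a function $f$ on a finite set $E\subset\Z^r$, let $\|f\|_E$ be the infimum of $\sum_i|c_i|$ over all finite expansions $f(z)=\sum_ic_i\,e(\lambda_i\cdot z)$ that are valid on $E$, with $\lambda_i\in\R^r$.
\end{defn}

This norm is subadditive and submultiplicative, and $\|1\|_E\le1$. If $E\subset[-Y,Y]^r$ with $Y\ge2$, then the indicator function of any half-space has norm $O(\log Y)$, by Lemma~\ref{LEM:HALF} in the appendix.

\begin{proof}[Proof of Theorem~\ref{THM:SLAB}]
We may assume that $J\cap\Sigma$ contains a point $j^0$. Let $\nu'$ be a unit normal of $\Sigma$, and let $\nu$ be the unit vector in the direction of $(M^{\mathsf T})^{-1}\nu'$. For $j\in J\cap\Sigma$, we have
\[
\nu\cdot M(j-j^0)=O(1),\qquad|M(j-j^0)|\ll R.
\]
Form $A$ from this $\nu$, and put $x^0=x(h(j^0))$. By Lemma~\ref{LEM:LIFT}, there is a constant $c_0$, depending only on $d$ and $p$, such that $|A(x(h(j))-x^0)|\le c_0$ for all $j\in J\cap\Sigma$. Fix $\psi$ as in Proposition~\ref{PROP:SMOOTH}, equal to $1$ on the ball of radius $c_0$.

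Write $h\in\OK$ as $\sum_{a<n}t_a\theta_0^a$, with $t=t(h)\in\Z^n$, and put $j(h)=(t_{n-d},\dots,t_{n-1})$. An element $h$ has the form $h(j)$ with $j\in J\cap\Sigma$ if and only if
\[
j(h)\in[0,R-1]^d\cap\Sigma\qquad\text{and}\qquad0\le\ell_a(j(h))-t_a<1\quad(0\le a<n-d),
\]
and then $j=j(h)$. These conditions say that $t(h)$ lies in a $(2n+2)$-polyhedron $\Pi\subset\R^n$. By (\ref{EQ:YQ}), the sum in the theorem equals
\[
\sum_{h\in\OK}\one_\Pi(t(h))\,\psi\big(A(x(h)-x^0)\big)\,e\Big(\lambda\cdot j(h)+\frac{Q_m(h)}q\Big).
\]
Wherever the factor $\psi$ is nonzero, we have $|x(h)|\ll R$, and hence $|t(h)|\ll R$. On this range, $\one_\Pi$ has norm $O(L^{2n+2})$ by Lemma~\ref{LEM:HALF}. Expand $\one_\Pi$ accordingly. Since $t(h)$ and $j(h)$ are linear functions of $x(h)$, each resulting sum is of the kind bounded in Proposition~\ref{PROP:SMOOTH}.
\end{proof}

\section{The Case of the Cube}\label{SEC:CUBE}

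It is convenient to scale by $R$, so that the cells are the unit cubes $j+[0,1)^d$. For a polyhedron $C$, the error made in one cell is
\[
\delta_C(j)=\one_C\big(j+y(j)/q\big)-\vol\big(C\cap(j+[0,1)^d)\big).
\]

\begin{prop}\label{PROP:CELLS}
For all $k$-polyhedra $C$ and $\Pi$ in $\R^d$,
\[
\Big|\sum_{j\in J\cap\Pi}\delta_C(j)\Big|\ll ZL^{O(1)}.
\]
\end{prop}

\begin{proof}
Let $\Sigma_1,\Sigma_2,\dots$ be the slabs centered on the hyperplanes that bound the half-spaces defining $C$. There are at most $k$ of them. If $j$ lies in none of these slabs, then its cell is contained in $C$ or is disjoint from $C$, so $\delta_C(j)=0$.

Put $\mathcal Y=\{0,\dots,q-1\}^d$, and divide each cell into $q^d$ cubes of side $1/q$. A hyperplane meets $O(q^{d-1})$ of these, so
\[
\vol\big(C\cap(j+[0,1)^d)\big)=q^{-d}\sum_{y\in\mathcal Y}\one_C(j+y/q)+O(1/q).
\]
The slabs contain $O(R^{d-1})$ points of $J$, so by (\ref{EQ:Q}) the terms $O(1/q)$ contribute $O(1)$ in total. Assign each $j$ to the first slab containing it, and let
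\[
F_i(j,y)=\one_\Pi(j)\,\one_C(j+y/q)\prod_{i'<i}\big(1-\one_{\Sigma_{i'}}(j)\big).
\]
It remains to bound, for each $i$, the sum
\begin{equation}\label{EQ:EI}
\sum_{j\in J\cap\Sigma_i}\Big(F_i(j,y(j))-q^{-d}\sum_{y\in\mathcal Y}F_i(j,y)\Big).
\end{equation}

The function $F_i$ is built by a bounded number of products and differences from the indicators of half-spaces in $\R^{2d}$. Since $\log q\ll L$, Lemma~\ref{LEM:HALF} gives $\|F_i\|_{J\times\mathcal Y}\ll L^{O(1)}$. Expand $F_i$ in functions $e(\lambda\cdot j)\,e(\mu\cdot y)$, and then expand each factor $e(\mu\cdot y)$ by Lemma~\ref{LEM:CHAR}. We obtain a finite sum
\[
F_i(j,y)=\sum_{\lambda,m}c_{\lambda,m}\,e\Big(\lambda\cdot j+\frac{m\cdot y}q\Big),\qquad\sum_{\lambda,m}|c_{\lambda,m}|\ll L^{O(1)},
\]
valid on $J\times\mathcal Y$, with $\lambda\in\R^d$ and $m\in\F_q^d$. Averaging over $y\in\mathcal Y$ keeps precisely the terms with $m=0$. Hence (\ref{EQ:EI}) equals
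\[
\sum_\lambda\sum_{m\ne0}c_{\lambda,m}\sum_{j\in J\cap\Sigma_i}e\Big(\lambda\cdot j+\frac{m\cdot y(j)}q\Big),
\]
which is $\ll ZL^{O(1)}$ by Theorem~\ref{THM:SLAB}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:CUBE}]
For a $k$-polyhedron $C$ and its dilate $RC$, we have
\[
\#(P_R\cap C)-R^d\vol\big(C\cap[0,1)^d\big)=\sum_{j\in J}\delta_{RC}(j).
\]
Apply Proposition~\ref{PROP:CELLS} with $\Pi=\R^d$. Since $Z=N^{\frac12-\frac1{2d}+\frac{3d}{2n}}$ and $L^{O(1)}\ll N^{\frac d{2n}}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:ALLN}]
Choose $p$ so that $n>d$ and $2d/n\le\varepsilon$. Write $N=R_1^d+R_2^d+\cdots$, where each $R_i^d$ is the largest $d$th power not exceeding what remains. Let $P$ be the union of the sets $P_{R_i}$, with multiplicity. Then $D_k(P)\le\sum_iD_k(P_{R_i})$.

After $R_i^d$ has been subtracted, what remains is less than $(R_i+1)^d-R_i^d\ll R_i^{d-1}$. Thus $R_{i+1}\le R_i/2$ as long as $R_i$ exceeds a constant depending on $d$, and after that only $O(1)$ points are left. The bounds from Theorem~\ref{THM:CUBE} therefore add up to $O(N^{1/2-1/(2d)+\varepsilon})$.
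\end{proof}

\begin{rmk}
A polyhedron of bounded diameter meets a bounded number of integer translates of the unit cube. So the same bound holds on the torus $\R^d/\Z^d$, for instance for rotated boxes that wrap around it.
\end{rmk}

\section{The Case of the Disc}\label{SEC:DISC}

Let $d=2$, and choose $p$ so that $n>2$ and $4/n\le\varepsilon$. The disc $\Omega$ has radius $a=\sqrt{N/\pi}$, and we may assume that $a>10$. Put its center at $o=(a,a)$, and take $R=\lceil2a\rceil$. We use the jittered grid in the interior, and treat a thin boundary layer separately.

Let $I=\{j\in\Z^2:|j-o|\le a-3\}$, which is a subset of $J$. The cells $j+[0,1)^2$ with $j\in I$ cover the disc of radius $a-5$ about $o$, and they lie inside the disc of radius $a-1$. Let $\Omega'$ be the part of $\Omega$ outside these cells. Its area is the integer $N-|I|$.

Starting from the horizontal direction, cut $\Omega'$ by rays from $o$ into $N-|I|$ consecutive pieces of area $1$. The collection $P$ consists of the points $j+y(j)/q$ for $j\in I$, together with one point for each piece. That point is placed where the first of the two rays bounding the piece meets $\partial\Omega$.

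\begin{lem}\label{LEM:LAYER}
For every half-plane $C$, the number of the points on $\partial\Omega$ that lie in $C$ is $\area(\Omega'\cap C)+O(\sqrt a)$.
\end{lem}

\begin{proof}
The set $\Omega'$ contains the annulus $a-1\le|z-o|\le a$, so each piece subtends an angle $O(1/a)$. It is contained in the annulus $a-5\le|z-o|\le a$, so each piece, together with its point, has diameter $O(1)$. A piece can therefore contribute an error only if it lies in a strip of width $O(1)$ about $\partial C$. Any line meets the larger annulus in a set of length $O(\sqrt a)$. So the strip meets $\Omega'$ in area $O(\sqrt a)$, and contains $O(\sqrt a)$ pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:DISC}]
By Lemma~\ref{LEM:LAYER}, it suffices to bound $\sum_{j\in I}\delta_C(j)$. Write $\partial C=\{z:\nu\cdot(z-o)=b\}$ with $|\nu|=1$, and let $\nu^\perp$ be a unit vector orthogonal to $\nu$. We may assume that $|b|\le a$, since otherwise every term vanishes. Only the points $j$ in the slab $\Sigma=\{z:|\nu\cdot(z-o)-b|\le\sqrt2\}$ contribute. Define $s_0,s_1\ge0$ by
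\[
s_0^2=\max\big(0,\,(a-3)^2-(|b|+\sqrt2)^2\big),\qquad
s_1^2=\max\big(0,\,(a-3)^2-\max(0,|b|-\sqrt2)^2\big).
\]
Then $0\le s_1^2-s_0^2\ll a$, and so $s_1-s_0\ll\sqrt a$.

Let $\Pi=\{z\in\Sigma:|\nu^\perp\cdot(z-o)|<s_0\}$. This is a $4$-polyhedron, and all of its integer points belong to $I$. Every other point $j\in I\cap\Sigma$ satisfies $s_0\le|\nu^\perp\cdot(j-o)|\le s_1$, so there are $O(\sqrt a)$ such points. Since $|\delta_C(j)|\le1$, Proposition~\ref{PROP:CELLS} gives
\[
\Big|\sum_{j\in I}\delta_C(j)\Big|\ll R^{\frac12+\frac6n}L^{O(1)}+\sqrt a\ll N^{\frac14+\frac4n}.\qedhere
\]
\end{proof}

\appendix

\section{Expanding Half-Spaces in Characters}

The two lemmas below are versions of the classical method of completing sums. The first also uses the bound of Muroga, Toda and Takasu \cite{MTT} for the integer weights of a threshold function, whose short proof we include.

\begin{lem}\label{LEM:HALF}
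Let $Y\ge2$ and $E=\Z^r\cap[-Y,Y]^r$. For every open or closed half-space $C\subset\R^r$, we have $\|\one_C\|_E\ll\log Y$, with a constant depending only on $r$.
\end{lem}

\begin{proof}
Since $E$ is finite, we can move the boundary of $C$ slightly and rescale its equation to find $(w,b)\in\R^r\times\R$ with
\[
w\cdot z-b\ge1\quad(z\in E\cap C),\qquad w\cdot z-b\le-1\quad(z\in E\setminus C).
\]
These inequalities in the unknowns $(w,b)$ define a nonempty polyhedron. It contains no line, because the vectors $(z,-1)$ with $z\in E$ span $\R^{r+1}$. So it has a vertex.

By Cramer's rule, the coordinates of this vertex are fractions with a common denominator and with integer numerators of size $O(Y^{r+1})$. Clearing the denominator gives an affine function $f$ with integer coefficients that is positive exactly at the points of $E$ lying in $C$. On $E$ it satisfies $|f|\le Y'$, for some positive integer $Y'\ll Y^{r+2}$.

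The Fourier coefficients $c_t$ of the indicator of $\{1,\dots,Y'\}$ in $\Z/(2Y'+1)\Z$ satisfy $|c_t|\ll1/(1+|t|)$ for $|t|\le Y'$. On $E$ we have
\[
\one_C(z)=\sum_{|t|\le Y'}c_t\,e\Big(\frac{tf(z)}{2Y'+1}\Big),
\]
and $\sum_t|c_t|\ll\log Y$.
\end{proof}

\begin{lem}\label{LEM:CHAR}
For every $\mu\in\R^d$ there are numbers $a_m$, with $\sum_m|a_m|\ll(\log q)^d$, such that
\[
e(\mu\cdot y)=\sum_{m\in\F_q^d}a_m\,e(m\cdot y/q)\qquad\text{for all }y\in\{0,\dots,q-1\}^d.
\]
\end{lem}

\begin{proof}
By taking products, we may assume that $d=1$. Then $a_m=q^{-1}\sum_{y=0}^{q-1}e((\mu-m/q)y)$. Summing the geometric series gives $|a_m|\le\min\big(1,(2q\|\mu-m/q\|)^{-1}\big)$, where $\|\cdot\|$ is the distance to the nearest integer. The sum of these bounds over $m$ is $O(\log q)$.
\end{proof}

\end{document}
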